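\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Milnor fibers and the problems of Lewis and Simon]{Milnor fibers and gradient flows of real forms:\\ the problems of Lewis and Simon on polynomial solutions}
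\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35J92, 53A10; Secondary 35C11, 35J94, 32S55, 58E05}
\keywords{Infinity-Laplacian, $p$-harmonic polynomials, minimal surface equation, Bernstein problem, gradient flow, Milnor fiber, Lie norm, mountain pass}

\begin{abstract}
We determine, in all degrees and dimensions, the real forms $u$ for which $|\nabla u|^{2}$ divides the $\infty$-Laplacian $\Delta_{\infty}u$. Up to a rotation and a constant factor, they are the powers of $x_{1}$ and of $x_{1}^{2}+\dots+x_{d}^{2}$. We deduce that for $1<p<\infty$, $p\neq2$, every $p$-harmonic polynomial is affine and a nonconstant real analytic $p$-harmonic function has no critical points, which answers a question of J.~L.~Lewis from 1980. We also deduce that every polynomial solution of the minimal surface equation is affine, which answers a question of L.~Simon. The proof is topological. The divisibility forces the complex gradient flow of $u$ to preserve the set where its velocity is null. We show that this rules out mountain passes of the Lie norm on the Milnor fiber $\{u=1\}$ away from the complex multiples of real points.
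\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Forms and the \texorpdfstring{$\infty$}{infinity}-Laplacian}\label{ssec:1.1}
By a \emph{form} we mean a nonzero homogeneous polynomial on $\R^{n}$ with real coefficients and of degree $m\geq1$. Several classical nonlinear equations are built from the Laplacian and the $\infty$-Laplacian
\[
\Delta_{\infty}u=\langle(\operatorname{Hess}u)\nabla u,\nabla u\rangle=\tfrac12\langle\nabla|\nabla u|^{2},\nabla u\rangle .
\]
For $p\in\R$ put
\begin{equation}\label{eq:Lp}
\cL_{p}u=|\nabla u|^{2}\Delta u+(p-2)\Delta_{\infty}u .
\end{equation}
Where $\nabla u\neq0$, the equation $\cL_{p}u=0$ is the $p$-Laplace equation $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$, and $|\nabla u|^{-3}\cL_{1}u$ is the mean curvature of the level sets of $u$.

For polynomials such equations lead to divisibility conditions. The condition that $u$ divide $\cL_{1}u$ describes Hsiang's algebraic minimal cones \cite{Hsiang67}, and it has many solutions already in degree three \cite{NTV14}. Fox and Tkachev \cite{FT26} recently studied the related equation $\Delta_{\infty}u=54\,\theta|x|^{2}u$ for cubic forms. They showed that it is a conservation law for the gradient flow of $u$, and derived rigidity results from the dynamics. In \cite[Remark~3.2]{FT26} they also recall Lewis's question on the equation $\cL_{p}u=0$, whose cubic case is accessible through the idempotents of the algebra of $u$.

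If $p\neq2$, a polynomial solution of $\cL_{p}u=0$ satisfies a condition in which $p$ no longer appears:
\begin{equation}\label{eq:div}
|\nabla u|^{2}\ \text{ divides }\ \Delta_{\infty}u .
\end{equation}
In other words, the normalized $\infty$-Laplacian $\Delta_{\infty}u/|\nabla u|^{2}$ is a polynomial. Our main result lists all forms with this property.

\begin{mtheorem}\label{mthm:A}
A form $u$ of degree $m$ on $\R^{n}$ satisfies \eqref{eq:div} if and only if, in suitable orthonormal coordinates and with some $\kappa\in\R\setminus\{0\}$,
\begin{equation}\label{eq:models}
u=\kappa\,x_{1}^{m}\qquad\text{or}\qquad u=\kappa\,(x_{1}^{2}+\dots+x_{d}^{2})^{m/2},\quad m\text{ even},\ 2\leq d\leq n .
\end{equation}
\end{mtheorem}

No assumption is made on the degree, on the dimension or on the singularities of $u$. The theorem settles two problems, which we now describe.

\subsection{The problem of Lewis}\label{ssec:1.2}
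Let $1<p<\infty$, $p\neq2$. A \emph{$p$-harmonic function} is a continuous weak solution of the $p$-Laplace equation. It is of class $C^{1,\alpha}$, and it is real analytic away from its critical points \cite{Lewis77}. Critical points do occur, even isolated ones in every dimension \cite{Aronsson86,KS26}. Lewis \cite{Lewis80} proved that in the plane a nonconstant real analytic $p$-harmonic function has none, and raised the question for higher dimensions. An affirmative answer is equivalent to the nonexistence of $p$-harmonic forms of degree $m\geq2$, which is stated as Conjecture~1.1 in \cite{Tkachev16}.

The conjecture has been proved for $n=2$ and for $m=2$ by Lewis \cite{Lewis80}, for $m=3$ by Tkachev \cite{Tkachev16}, and for $m=4$ and for $(m,n)=(5,3)$ by Lewis and Vogel \cite{LV16}. Very recently Manfredi and Sobral \cite{MS26} proved it in all degrees when $p\geq n$. We prove it in full.

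\begin{mtheorem}\label{mthm:B}
Let $n\geq1$ and $1<p<\infty$, $p\neq2$.
\begin{itemize}
\item[(i)] Every $p$-harmonic polynomial on $\R^{n}$ is affine.
\item[(ii)] A function $w$ that is $p$-harmonic near a point $x_{0}$ admits no expansion
\[
w(x_{0}+x)=w(x_{0})+u(x)+o(|x|^{m}),\qquad x\to0,
\]
in which $u$ is a form of degree $m\geq2$.
\item[(iii)] A nonconstant real analytic $p$-harmonic function on a connected open subset of $\R^{n}$ has no critical points.
\end{itemize}
\end{mtheorem}

Thus a $p$-harmonic function that is not constant near $x_{0}$ is real analytic near $x_{0}$ if and only if its gradient at $x_{0}$ is nonzero.

\subsection{The problem of Simon}\label{ssec:1.3}
The graph of $w:\R^{n}\to\R$ is minimal if and only if
\begin{equation}\label{eq:mse}
(1+|\nabla w|^{2})\Delta w-\Delta_{\infty}w=0 .
\end{equation}
Entire solutions are affine for $n\leq7$ \cite{Simons68}. For $n\geq8$ nonaffine ones were constructed by Bombieri, De Giorgi and Giusti \cite{BDG69}, and further examples by Simon \cite{Simon89}. None of these is explicit, and Simon \cite{Simon97} asked whether \eqref{eq:mse} has a nonaffine polynomial solution.

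Guo \cite{Guo24} proved a structure theorem for such a polynomial. He showed, among other things, that its degree is at least $4$ and that the tangent cone at infinity of its graph is not a cylinder over an isoparametric cone. He also pointed out that its leading form satisfies $\cL_{1}u=0$, that powers of linear forms are the only known forms with this property, and that these cannot occur as the leading form. We show that there are no others.

\begin{mtheorem}\label{mthm:C}
Let $n\geq1$.
\begin{itemize}
\item[(i)] If $u$ is a form on $\R^{n}$ and a nonempty open part of a level set $\{u=c\}$, $c\neq0$, has zero mean curvature, then $u$ is a constant multiple of a power of a linear form.
\item[(ii)] Every polynomial solution of the minimal surface equation \eqref{eq:mse} on $\R^{n}$ is affine.
\end{itemize}
\end{mtheorem}

Hsiang's cones show that the hypothesis $c\neq0$ in (i) cannot be omitted.

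\subsection{The complex gradient flow and the Milnor fiber}\label{ssec:1.4}
Extend $u$ to $\C^{n}$, and extend the inner product \emph{bilinearly}, $\langle z,z'\rangle=\sum z_{j}z'_{j}$. Put
\begin{equation}\label{eq:qQ}
q(z)=\langle z,z\rangle,\qquad\|z\|^{2}=\langle z,\bar z\rangle,\qquad Q(z)=q(\nabla u(z)).
\end{equation}
A vector $z$ is \emph{null} if $q(z)=0$. The polynomial $Q$ is the holomorphic extension of $|\nabla u|^{2}$. Along the solutions of the gradient flow in complex time,
\begin{equation}\label{eq:flow}
\dot z=\nabla u(z),
\end{equation}
we have
\begin{equation}\label{eq:flowrules}
\dot u=Q,\qquad\dot Q=2\Delta_{\infty}u .
\end{equation}
So \eqref{eq:div} says that $Q$ is a Darboux polynomial of \eqref{eq:flow}. We shall only need the following consequence of this.

\begin{definition}\label{def:null}
A form $u$ is \emph{null-preserving} if $Q$ vanishes identically along every local holomorphic solution of \eqref{eq:flow} that starts at a point where $Q=0$ and $u\neq0$.
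\end{definition}

Let $\cR=\{\lambda x:\lambda\in\C,\ x\in\R^{n}\}$. The \emph{Milnor fiber} of $u$ and its \emph{real locus} are
\begin{equation}\label{eq:MS}
M=\{z\in\C^{n}:u(z)=1\},\qquad S=M\cap\cR .
\end{equation}
By Euler's identity $M$ is a complex manifold. The set $S$ consists of copies of the real hypersurfaces $\{u=1\}$ and $\{u=-1\}$, multiplied by the $m$-th roots of $1$ and of $-1$, respectively.

\begin{mtheorem}\label{mthm:D}
If $u$ is null-preserving, then each connected component of $M$ contains exactly one connected component of $S$.
\end{mtheorem}

Theorem~\ref{mthm:A} follows quickly. The Milnor fiber of a form that is not a multiple of a proper power is connected, whereas $S$ is disconnected as soon as $m\geq3$. Hence a null-preserving form is a multiple of a power of a linear or quadratic form.

\subsection{Relation to earlier methods}\label{ssec:1.5}
Reading $\Delta_{\infty}u$ as a derivative along gradient curves goes back to Aronsson \cite{Aronsson67}. The idea of treating a polynomial equation for $\Delta_{\infty}u$ as an invariance property of \eqref{eq:flow} is taken from \cite{FT26}. The arguments of \cite{Tkachev16,FT26} expand the equation at an idempotent, that is, at a real critical point of $u$ on a sphere. We work instead at complex points where $\nabla u$ is null, and these points are produced by the topology of $M$. This is why the degree plays no role.

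The tools are classical. They are the Lie norm (see \cite{Morimoto98}), the connectedness criterion for Milnor fibers (see \cite{Dimca92}), and critical point theory for a norm on an affine manifold, in the spirit of Andreotti and Frankel \cite{AF59}. The minimax argument in Subsection~\ref{ssec:3.5} is a finite-dimensional variant of Hofer's description of mountain pass points \cite{Hofer85}. Everything needed for Theorems~\ref{mthm:A} and \ref{mthm:D} is proved below. The new steps are the use of the Lie norm for this problem and Lemmas~\ref{lem:contact} and \ref{lem:nopass}.

\medskip\noindent\textbf{Principal notation.}
\begin{center}
\small
\begin{tabular}{p{0.2\textwidth}p{0.72\textwidth}}
\hline
$\cL_{p}$ & the $p$-Laplace operator in polynomial form; \eqref{eq:Lp}\\
$q$, $\|\cdot\|$, $Q$ & the complex quadratic form, the Hermitian norm, and $q(\nabla u)$; \eqref{eq:qQ}\\
$\cR$, $M$, $S$ & complex multiples of real vectors, the Milnor fiber, its real locus; \eqref{eq:MS}\\
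$\xi$, $E$ & a unit null vector and the orthogonal complement of $\xi,\bar\xi$; \eqref{eq:split}\\
$N$, $\Phi$ & the Lie norm and the height function; \eqref{eq:N}, \eqref{eq:Phi}\\
$\Omega$, $\Omega_{1}$, $\pi$ & the sets $\{u\neq0\}$, $\{|u-1|<1\}$, and the retraction $\Omega_{1}\to M$; \eqref{eq:pi}\\
\hline
\end{tabular}
\end{center}

\subsection{Organization}\label{ssec:1.6}
Section~\ref{sec:prelim} contains elementary facts and two examples. Theorem~\ref{mthm:D} is proved in Section~\ref{sec:locus} and Theorem~\ref{mthm:A} in Section~\ref{sec:class}. Theorems~\ref{mthm:B} and \ref{mthm:C} are derived in Section~\ref{sec:pde}, and Section~\ref{sec:final} lists some questions that remain open.

\medskip\noindent\textbf{Conventions.}
All four theorems are obvious for $n=1$, so we assume $n\geq2$. Paths are continuous and defined on compact intervals. The \emph{order} of a vector-valued holomorphic germ is the least order of vanishing of its components.

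\section{Preliminaries}\label{sec:prelim}

\subsection{Null-preserving forms}
We first record how Definition~\ref{def:null} relates to \eqref{eq:div}, to powers and to quadratic forms.

\begin{lemma}\label{lem:null}
\begin{itemize}
\item[(i)] A form that satisfies \eqref{eq:div} is null-preserving.
\item[(ii)] If $v$ is a form and $u=\kappa v^{k}$ is null-preserving, then so is $v$.
\item[(iii)] A null-preserving quadratic form is a multiple of $x_{1}^{2}+\dots+x_{d}^{2}$, $1\leq d\leq n$, in suitable orthonormal coordinates.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The identity $\Delta_{\infty}u=\Lambda Q$, with a polynomial $\Lambda$, holds on $\C^{n}$. By \eqref{eq:flowrules}, along a solution $Q$ satisfies the linear equation $\dot Q=2\Lambda Q$. If it vanishes initially, it vanishes identically.

(ii) On $\{v\neq0\}$ the field $\nabla u=\kappa kv^{k-1}\nabla v$ is a nowhere vanishing holomorphic multiple of $\nabla v$. So the two fields are null at the same points, and their local trajectories agree up to a holomorphic change of time.

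(iii) Write $u=\sum s_{j}x_{j}^{2}$, and suppose that $s_{1},s_{2}$ are nonzero and distinct. At the point $z=(s_{1}^{-1},is_{2}^{-1},0,\dots,0)$ we have $\nabla u=(2,2i,0,\dots,0)$, and therefore
\[
Q=0,\qquad u=s_{1}^{-1}-s_{2}^{-1}\neq0,\qquad\Delta_{\infty}u=8(s_{1}-s_{2})\neq0 .
\]
By \eqref{eq:flowrules}, $u$ is not null-preserving. Hence all nonzero $s_{j}$ are equal.
\end{proof}

\subsection{The Lie norm}
A \emph{unit null vector} is a vector $\xi$ with $q(\xi)=0$ and $\langle\xi,\bar\xi\rangle=1$. It determines a splitting
\begin{equation}\label{eq:split}
\C^{n}=\C\xi\oplus\C\bar\xi\oplus E,\qquad E=\{y:\langle y,\xi\rangle=\langle y,\bar\xi\rangle=0\},
\end{equation}
where $E$ is stable under complex conjugation. We write $\nabla_{E}u$ for the $E$-component of $\nabla u$. Up to the factor $\sqrt2$, the \emph{Lie norm} is
\begin{equation}\label{eq:N}
N(z)=\Bigl(\tfrac12\|z\|^{2}+\tfrac12\sqrt{\|z\|^{4}-|q(z)|^{2}}\Bigr)^{1/2}.
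\end{equation}
It is continuous and invariant under the real orthogonal group, and it satisfies $N(\lambda z)=|\lambda|N(z)$ and $\|z\|/\sqrt2\leq N(z)\leq\|z\|$. The property that matters for us is (iii) below: wherever $N$ is smooth, its complex gradient is a null vector.

\begin{lemma}\label{lem:lie}
\begin{itemize}
\item[(i)] Every $z\in\C^{n}$ can be written as $z=\alpha\xi+\beta\bar\xi$ with a unit null vector $\xi$ and $|\beta|\leq|\alpha|$. For any such representation $N(z)=|\alpha|$, and $z\in\cR$ if and only if $|\beta|=|\alpha|$. Moreover $\cR=\{z:|q(z)|=\|z\|^{2}\}$, so $\cR$ is closed.
\item[(ii)] If $a,b\in\R^{n}$ are orthogonal, then $N(a+ib)=(|a|+|b|)/\sqrt2$.
\item[(iii)] $N$ is smooth on $\C^{n}\setminus\cR$, and at $z=\alpha\xi+\beta\bar\xi$ with $|\beta|<|\alpha|$,
\begin{equation}\label{eq:dN}
d(\log N)_{z}(h)=\re\langle h,\alpha^{-1}\bar\xi\rangle,\qquad h\in\C^{n}.
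\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\vartheta\in\R$ with $q(e^{-i\vartheta}z)\geq0$. Then $e^{-i\vartheta}z=a+ib$ with real vectors $a\perp b$, $|a|\geq|b|$. Since $\|z\|^{2}=|a|^{2}+|b|^{2}$ and $|q(z)|=|a|^{2}-|b|^{2}$, the equality $|q(z)|=\|z\|^{2}$ gives $b=0$ and so $z\in\cR$. The converse is clear. Write $a=|a|e_{1}$ and $b=|b|e_{2}$ with orthonormal $e_{1},e_{2}$, and put $\xi=(e_{1}+ie_{2})/\sqrt2$. Then
\[
\sqrt2\,(a+ib)=(|a|+|b|)\,\xi+(|a|-|b|)\,\bar\xi ,
\]
which gives the representation in (i). For any unit null vector $\xi$ and any $y\in E$,
\begin{equation}\label{eq:coords}
\|\alpha\xi+\beta\bar\xi+y\|^{2}=|\alpha|^{2}+|\beta|^{2}+\|y\|^{2},\qquad q(\alpha\xi+\beta\bar\xi+y)=2\alpha\beta+q(y).
\end{equation}
With $y=0$ this proves the rest of (i). Part (ii) is a direct substitution in \eqref{eq:N}.

The inner radicand in \eqref{eq:N} is positive off $\cR$, so $N$ is smooth there. By \eqref{eq:coords}, the differential of $N$ at $z$ vanishes on $E$. On $\C\xi\oplus\C\bar\xi$ we have $N(z')=|\langle z',\bar\xi\rangle|$ for $z'$ near $z$, by (i). These two facts give \eqref{eq:dN}.
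\end{proof}

\subsection{The Milnor fiber}\label{ssec:2.3}
Let $u$ be a form of degree $m$ and $\Omega=\{z\in\C^{n}:u(z)\neq0\}$. On $\Omega$ define the \emph{height}
\begin{equation}\label{eq:Phi}
\Phi(z)=\log N(z)-\tfrac1m\log|u(z)| .
\end{equation}
It satisfies $\Phi(\lambda z)=\Phi(z)$ for $\lambda\in\C\setminus\{0\}$, and $\Phi=\log N$ on $M$. We put
\[
M_{<c}=\{z\in M:\Phi(z)<c\},\qquad M_{\leq c}=\{z\in M:\Phi(z)\leq c\}.
\]
Since $M$ is closed in $\C^{n}$ and $0\notin M$, the height is bounded below on $M$ and each $M_{\leq c}$ is compact.

Let $\gamma$ be a path in $\Omega$ starting at a point of $M$. Dividing $\gamma$ by the continuous $m$-th root of $u\circ\gamma$ with initial value $1$, we get a path in $M$ with the same initial point, the \emph{normalization} of $\gamma$. This operation does not change the height or membership in $\cR$. The same is true of the continuous retraction
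\begin{equation}\label{eq:pi}
\pi:\Omega_{1}=\{z:|u(z)-1|<1\}\to M,\qquad\pi(z)=u(z)^{-1/m}z,
\end{equation}
defined with the principal branch of the root.

We call $u$ \emph{primitive} if it cannot be written as $\kappa v^{k}$ with $\kappa\in\R$, a form $v$ and $k\geq2$.

\begin{lemma}\label{lem:milnor}
\begin{itemize}
\item[(i)] If $u$ is primitive, then $M$ is connected.
\item[(ii)] If $m\geq3$, then $S$ is nonempty and disconnected.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Factor $u=\prod u_{j}^{k_{j}}$ over $\C$, with irreducible and pairwise nonproportional $u_{j}$, and let $k$ be the greatest common divisor of the $k_{j}$. Then $u=v_{1}^{k}$ for a complex homogeneous polynomial $v_{1}$. The polynomial $\bar v_{1}$ with conjugate coefficients has the same $k$-th power, so $\bar v_{1}=\omega v_{1}$ with $\omega^{k}=1$. Hence $v=\omega^{1/2}v_{1}$ is real and $u=\pm v^{k}$. By primitivity, $k=1$.

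The group $\mu_{m}$ of $m$-th roots of unity acts on $M$ by scalar multiplication. The set $\Omega$ is path connected, being the complement of a complex hypersurface. Normalizing a path between two points of $M$, we see that $\mu_{m}$ permutes the components of $M$ transitively. As $\mu_{m}$ is abelian, all components have the same stabilizer $H$.

Take a smooth point of $\{u_{j}=0\}$ where the other factors do not vanish, and a small loop around it in a transversal complex line. After multiplication by a constant, the loop starts at a point $z\in M$. Along it $u$ winds $k_{j}$ times around $0$, so its normalization joins $z$ to $\zeta^{-k_{j}}z$, where $\zeta$ is the standard generator of $\mu_{m}$. Thus $\zeta^{k_{j}}\in H$ for all $j$. Since $k=1$, we get $H=\mu_{m}$, and $M$ is connected.

(ii) Any real $x$ with $u(x)\neq0$ has a complex multiple in $M$, so $S\neq\emptyset$. The function $\chi=q/|q|$ is continuous on $S$. If $z=\lambda x\in S$ with $x$ real, then $\lambda^{m}=1/u(x)$ is real and $\chi(z)=\lambda^{2}/|\lambda|^{2}$, so $\chi(z)^{m}=1$. Thus $\chi$ takes finitely many values. It is not constant, because $\zeta z\in S$ and $\chi(\zeta z)=\zeta^{2}\chi(z)$, with $\zeta^{2}\neq1$ for $m\geq3$.
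\end{proof}

\subsection{Two examples}
The first example shows how the components of $S$ are joined inside $M$ for an ordinary form. The second shows that the reality of $u$ is essential.

\begin{example}\label{ex:fermat}
Let $n=2$, $m\geq2$, $\xi=(1,i)/\sqrt2$ and $z=\alpha\xi+\beta\bar\xi$. A suitable multiple of the harmonic form $\re(x_{1}+ix_{2})^{m}$ is $u=\alpha^{m}+\beta^{m}$. Then $M$ is an affine Fermat curve, $N=\max(|\alpha|,|\beta|)$, and $S$ consists of the $m^{2}$ arcs on which $\re\alpha^{m}=\frac12$. Near the point $(\alpha,\beta)=(1,0)$ we have
\[
\Phi=\tfrac1m\log|1-\beta^{m}|\qquad\text{on }M,
\]
so $m$ separate sectors of $M_{<0}$ meet there. This point is a mountain pass. The gradient $\nabla u=m\bar\xi$ at it is null, but the flow leaves the zero set of $Q=2m^{2}(\alpha\beta)^{m-1}$ at once.
\end{example}

\begin{example}\label{ex:complex}
Let $n\geq3$, write $z=s\xi+t\bar\xi+y$ according to \eqref{eq:split}, and consider the cubic $u=s^{2}t-\frac14s\,q(y)$, whose coefficients are not real. The flow \eqref{eq:flow} is $\dot s=s^{2}$, $\dot t=2st-\frac14q(y)$, $\dot y=-\frac12sy$, and
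\[
Q=4s^{3}t-\tfrac14s^{2}q(y),\qquad\Delta_{\infty}u=\tfrac52\,sQ,\qquad\Delta u=\tfrac12(10-n)s .
\]
So \eqref{eq:div} holds, and $\cL_{p}u=0$ for $p=n/5$. For real $s,t,y$ this cubic is a real form on Minkowski space. Hence Theorems~\ref{mthm:A} and \ref{mthm:B}(i) are false for complex coefficients and for indefinite metrics.
\end{example}

\section{The real locus of the Milnor fiber}\label{sec:locus}

\subsection{The idea of the proof}\label{ssec:3.1}
We follow the sets $M_{<c}$ as $c$ increases. By the maximum principle, each of their components meets $S$. Suppose that two components of $S$ lie in the same component of $M$. Then at some level two parts of $M_{<c}$ attached to different parts of $S$ must touch. They cannot touch at a point of $S$, because the height increases linearly in the directions normal to $S$. So they touch at a critical point $z_{0}\notin\cR$ of the height. By \eqref{eq:dN}, the vector $\nabla u(z_{0})$ is null.

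If $u$ is null-preserving, the whole trajectory of \eqref{eq:flow} through $z_{0}$ is then a null curve in $M$. Let $t$ be a complex parameter on its tangent line. The null condition implies that, for some $k\geq1$, the gradient of the height transversal to this line has size $|t|^{k}$, while the height varies only by $O(|t|^{2k+1})$ along the line. A transversal step of length proportional to $|t|^{k}$ lowers the height by a multiple of $|t|^{2k}$, which is the larger quantity. Doing this for all $t$ on a small circle gives a closed loop below the level of $z_{0}$. Every nearby point below that level can be joined to the loop, so $z_{0}$ is not a mountain pass.

Throughout this section $u$ is a form of degree $m$. The critical points of the height need not be isolated or nondegenerate.

\subsection{Descent to the real locus}\label{ssec:3.2}
The lemmas of this subsection hold for every form. We shall use the following consequence of the maximum principle.
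\begin{itemize}
\item[$(*)$] If $P$ is a polynomial in one complex variable, $\varrho>0$ and $|P(\tau_{0})|>\varrho$, then $\tau_{0}$ can be joined to the boundary of any closed disc containing it by a path in that disc along which $|P|>\varrho$.
\end{itemize}
Indeed, the component of the open set $\{|P|>\varrho\}$ that contains $\tau_{0}$ is unbounded.

\begin{lemma}\label{lem:line}
If $\xi$ is a unit null vector and $\alpha\neq0$, then the polynomial $P(\tau)=u(\alpha\xi+\tau\bar\xi)$ is not a nonzero constant.
\end{lemma}
\begin{proof}
Its constant term is $\alpha^{m}u(\xi)$. The coefficient of $\tau^{m}$ is $u(\bar\xi)$, which equals $\overline{u(\xi)}$ because $u$ is real. These two numbers vanish simultaneously.
\end{proof}

\begin{lemma}\label{lem:descent}
\begin{itemize}
\item[(i)] Every $z\in M\setminus S$ lies in the closure of $M_{<\Phi(z)}$.
\item[(ii)] Every point of $M_{<c}$ can be joined to a point of $S$ by a path in $M_{<c}$.
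\end{itemize}
\end{lemma}
\begin{proof}
In (ii) we may also assume that the point $z$ is not in $S$. Write $z=\alpha\xi+\beta\bar\xi$ with $|\beta|<|\alpha|$, and let $P$ be as in Lemma~\ref{lem:line}. Since $P(\beta)=1$, the polynomial $P$ is nonconstant. By Lemma~\ref{lem:lie}(i),
\[
\Phi(\alpha\xi+\tau\bar\xi)=\log|\alpha|-\tfrac1m\log|P(\tau)|\qquad\text{if }|\tau|\leq|\alpha|,\ P(\tau)\neq0 .
\]
By the open mapping theorem there are $\tau_{j}\to\beta$ with $|P(\tau_{j})|>1$. The points $\pi(\alpha\xi+\tau_{j}\bar\xi)$ prove (i). If $\Phi(z)<c$, then by $(*)$ we can join $\beta$ to the circle $|\tau|=|\alpha|$ within the disc $|\tau|\leq|\alpha|$, keeping $|P|>|\alpha|^{m}e^{-mc}$. The corresponding path $\alpha\xi+\tau\bar\xi$ has height less than $c$ and ends in $\cR$. Its normalization proves (ii).
\end{proof}

\begin{lemma}\label{lem:valley}
Let $z_{0}\in S$ and let $W$ be a neighborhood of $z_{0}$ in $S$. Every $z\in M$ sufficiently close to $z_{0}$ can be joined to a point of $W$ by a path in $M$ along which the height does not increase.
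\end{lemma}
\begin{proof}
We have $|q(z_{0})|=\|z_{0}\|^{2}\neq0$, so there is a continuous branch $\lambda=\lambda(z)$ of $\sqrt{q(z)}$ near $z_{0}$. Write $z=\lambda(a+ib)$ with real vectors $a,b$, which depend continuously on $z$. From $q(a+ib)=1$ we get $a\perp b$ and $|a|^{2}-|b|^{2}=1$. At $z=z_{0}$ we also have $|a|^{2}+|b|^{2}=1$, so there $b=0$ and $a$ is a unit vector $a_{0}$ with $u(a_{0})\neq0$.

For $0\leq\tau\leq1$, Lemma~\ref{lem:lie}(ii) gives
\[
\frac{d}{d\tau}\,\Phi(a+i\tau b)=\frac{|b|}{|a|+\tau|b|}+\frac1m\Bigl\langle\im\frac{\nabla u}{u}(a+i\tau b),\,b\Bigr\rangle .
\]
The vector $(\nabla u/u)(a_{0})$ is real. So for $z$ close to $z_{0}$ the right side is at least $|b|/2$ for all $\tau\in[0,1]$. The points $\lambda(a+i\tau b)$ tend to $z_{0}$ uniformly in $\tau$ as $z\to z_{0}$. Hence for $z$ close to $z_{0}$ the path $\pi(\lambda(a+i\tau b))$, with $\tau$ decreasing from $1$ to $0$, is defined, starts at $z$, ends in $W$ and has nonincreasing height.
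\end{proof}

\subsection{The null trajectory through a critical point}\label{ssec:3.3}
Let $z_{0}=\alpha\xi+\beta\bar\xi\in M$ with $|\beta|<|\alpha|$. By \eqref{eq:dN}, the differential of $\Phi:\Omega\to\R$ at $z_{0}$ is
\[
d\Phi_{z_{0}}(h)=\re\bigl\langle h,\ \alpha^{-1}\bar\xi-\tfrac1m\nabla u(z_{0})\bigr\rangle,\qquad h\in\C^{n}.
\]
It vanishes if and only if
\begin{equation}\label{eq:critical}
\nabla u(z_{0})=m\alpha^{-1}\bar\xi .
\end{equation}
In that case $Q(z_{0})=0$. The next lemma is the only place in this section where Definition~\ref{def:null} is applied.

\begin{lemma}[Contact lemma]\label{lem:contact}
Let $u$ be null-preserving, and let $z_{0}$ as above satisfy \eqref{eq:critical}. For $t\in\C$ put
\[
\ell(t)=z_{0}+t\bar\xi,\qquad g(t)=\nabla_{E}u(\ell(t)).
\]
Then $g$ has a finite order $k\geq1$ at $t=0$, and
\begin{equation}\label{eq:contact}
u(\ell(t))=1+O(t^{2k+1}).
\end{equation}
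\end{lemma}
\begin{proof}
Consider the solution of \eqref{eq:flow} through $z_{0}$. By assumption $Q\equiv0$ along it, so $u\equiv1$ along it by \eqref{eq:flowrules}. Its initial velocity is a nonzero multiple of $\bar\xi$. We may therefore parametrize it by the $\bar\xi$-coordinate:
\[
\gamma(t)=\ell(t)+s(t)\xi+y(t),\qquad s(t)\in\C,\quad y(t)\in E,
\]
where $s$ and $y$ are holomorphic near $0$ and $s(0)=0$, $y(0)=y'(0)=0$. Then
\begin{equation}\label{eq:velocity}
\nabla u(\gamma(t))=f(t)\gamma'(t)=f(t)\bigl(\bar\xi+s'(t)\xi+y'(t)\bigr)
\end{equation}
with a holomorphic function $f$ satisfying $f(0)=m/\alpha\neq0$. By \eqref{eq:coords}, the condition $Q(\gamma(t))=0$ reads
\begin{equation}\label{eq:nullcurve}
2s'+q(y')=0 .
\end{equation}

If $y'\equiv0$, then $y\equiv0$ and, by \eqref{eq:nullcurve}, $s\equiv0$. Then $u(\ell(t))\equiv1$, contrary to Lemma~\ref{lem:line}. So $y'$ has a finite order $k\geq1$, and \eqref{eq:nullcurve} gives
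\[
y=O(t^{k+1}),\qquad s=O(t^{2k+1}),\qquad\gamma-\ell=O(t^{k+1}).
\]
By \eqref{eq:velocity},
\[
g(t)=\nabla_{E}u(\gamma(t))+O(t^{k+1})=f(t)y'(t)+O(t^{k+1}),
\]
so $g$ has order exactly $k$. Finally, Taylor's formula at the point $\gamma(t)$ and \eqref{eq:velocity} give
\begin{align*}
u(\ell(t))&=u(\gamma(t))-\langle\nabla u(\gamma(t)),\,s\xi+y\rangle+O(t^{2k+2})\\
&=1-f\cdot\bigl(s+\langle y',y\rangle\bigr)+O(t^{2k+2})=1+O(t^{2k+1}).\qedhere
\end{align*}
\end{proof}

For $n=2$ we have $E=0$, and the lemma says that a null-preserving form has no such point $z_{0}$.

\subsection{Absence of mountain passes}\label{ssec:3.4}
We now turn the contact lemma into a statement on connectedness.

\begin{lemma}\label{lem:nopass}
Let $u$ be null-preserving, $z_{0}\in M\setminus S$ and $c=\Phi(z_{0})$. Then $z_{0}$ has a neighborhood $V$ in $M$ such that any two points of $V\cap M_{<c}$ can be joined by a path in $M_{<c}$.
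\end{lemma}
\begin{proof}
If $d\Phi_{z_{0}}\neq0$, then $\Phi$ is part of a smooth coordinate system on $\C^{n}$ near $z_{0}$. So $z_{0}$ has a neighborhood $V'\subset\Omega_{1}$ for which $V'\cap\{\Phi<c\}$ is path connected. Applying $\pi$ to paths in this set, we see that $V=V'\cap M$ works.

Assume from now on that $z_{0}=\alpha\xi+\beta\bar\xi$, $|\beta|<|\alpha|$, satisfies \eqref{eq:critical}. Let $\ell$, $g$ and $k$ be as in Lemma~\ref{lem:contact}, and note that $c=\log|\alpha|$.

\smallskip
\emph{Step 1: coordinates.} For $y\in E$ define
\[
T_{y}x=\langle x,\bar\xi\rangle y+\langle x,\xi\rangle\bar y-\langle x,y\rangle\bar\xi-\langle x,\bar y\rangle\xi .
\]
The operator $T_{y}$ preserves $\R^{n}$, is skew-symmetric, depends $\R$-linearly on $y$, and satisfies $T_{y}\xi=y$, $T_{y}\bar\xi=\bar y$. Thus $\exp T_{y}$ is a real rotation. Put
\[
\Psi(t,y)=(\exp T_{y})\,\ell(t),\qquad t\in\C,\ y\in E .
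\]
For fixed $y$, the function $u(\Psi(t,y))$ is a polynomial in $t$. The differential of $\Psi$ in $y$ at $(t,0)$ is the $\R$-linear map
\begin{equation}\label{eq:J}
J_{t}:E\to E,\qquad J_{t}y=\alpha y+(\beta+t)\bar y,\qquad\|J_{t}y\|\geq(|\alpha|-|\beta+t|)\,\|y\| .
\end{equation}
In particular $J_{0}$ is invertible. Since $z_{0}$ and $\bar\xi$ span $\C\xi\oplus\C\bar\xi$, the map $(\lambda,t,y)\mapsto\lambda\Psi(t,y)$ is a diffeomorphism from a neighborhood of $(1,0,0)$ in $\C\times\C\times E$ onto a neighborhood of $z_{0}$ in $\C^{n}$. If $\lambda\Psi(t,y)\in M$ and $(\lambda,t,y)$ is close to $(1,0,0)$, then $\lambda\Psi(t,y)=\pi(\Psi(t,y))$. Hence $\pi\circ\Psi$ maps every small neighborhood of $(0,0)$ onto a neighborhood of $z_{0}$ in $M$.

Choose $0<r_{0}<|\alpha|-|\beta|$ so small that $|u\circ\Psi-1|\leq\frac12$ on the set $B=\{|t|\leq r_{0},\ \|y\|\leq r_{0}\}$. On $B$ we have $N(\Psi(t,y))=N(\ell(t))=|\alpha|$, and therefore
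\[
\Phi\circ\pi\circ\Psi=c-\tfrac1mG,\qquad\text{where }G(t,y)=\log|u(\Psi(t,y))| .
\]
It remains to show that all points of $B_{+}=B\cap\{G>0\}$ close to $(0,0)$ lie in one path component of $B_{+}$.

\smallskip
\emph{Step 2: a loop in $B_{+}$.} Regard $E$ as a real Euclidean space with the norm $\|\cdot\|$, and let $h(t)\in E$ be the gradient of $y\mapsto G(t,y)$ at $y=0$. It represents the real linear functional
\[
y\mapsto\re\frac{\langle g(t),J_{t}y\rangle}{u(\ell(t))} .
\]
At $y=J_{t}^{-1}\bigl(u(\ell(t))\,\overline{g(t)}\bigr)$ this functional equals $\|g(t)\|^{2}$. By \eqref{eq:J}, the norm of this $y$ is at most a constant times $\|g(t)\|$. So $\|h(t)\|$ is at least a positive constant times $\|g(t)\|$. By Lemma~\ref{lem:contact}, after decreasing $r_{0}$ there are constants $c_{1},C>0$ such that on $B$
\begin{equation}\label{eq:estimates}
\|h(t)\|\geq c_{1}|t|^{k},\qquad|G(t,0)|\leq C|t|^{2k+1},\qquad\|D_{y}^{2}G(t,y)\|\leq C,
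\end{equation}
where the last norm is the operator norm.

Put $a=c_{1}\delta^{k}$ and $r=a/(4C)$, where $\delta\in(0,r_{0})$ is so small that
\begin{equation}\label{eq:delta}
2r\leq r_{0},\qquad\frac{ar}{2}=\frac{c_{1}^{2}\delta^{2k}}{8C}>C\delta^{2k+1}.
\end{equation}
The unit vector $\nu(t)=h(t)/\|h(t)\|$ is continuous on the circle $|t|=\delta$. By \eqref{eq:estimates},
\begin{equation}\label{eq:monotone}
D_{y}G(t,y)\,\nu(t)\geq a-2Cr=\frac a2\qquad\text{for }|t|=\delta,\ \|y\|\leq2r .
\end{equation}
Hence $G(t,r\nu(t))\geq-C\delta^{2k+1}+ar/2>0$ for $|t|=\delta$, by \eqref{eq:delta}. So the loop
\[
\Gamma=\{(t,r\nu(t)):|t|=\delta\}
\]
lies in $B_{+}$. By compactness there is $\eta\in(0,r)$ such that
\begin{equation}\label{eq:tube}
G(t,r\nu(t)+y)>0\qquad\text{for }|t|=\delta,\ \|y\|\leq\eta .
\end{equation}

\smallskip
\emph{Step 3: joining a point to the loop.} Let $(t_{0},y_{0})\in B_{+}$ with $|t_{0}|<\delta$ and $\|y_{0}\|<\eta$. Apply $(*)$ to the polynomial $t\mapsto u(\Psi(t,y_{0}))$ with $\varrho=1$. This gives a path in $B_{+}$ from $(t_{0},y_{0})$ to a point $(t_{1},y_{0})$ with $|t_{1}|=\delta$. Next follow the segment from $(t_{1},y_{0})$ to $(t_{1},y_{0}+r\nu(t_{1}))$. Along it $G$ increases by \eqref{eq:monotone}, so it lies in $B_{+}$. Finally follow the segment from there to $(t_{1},r\nu(t_{1}))\in\Gamma$, which lies in $B_{+}$ by \eqref{eq:tube}. Since $\Gamma$ is path connected, the lemma is proved.
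\end{proof}

\subsection{Proof of Theorem~\ref{mthm:D}}\label{ssec:3.5}
Let $M'$ be a component of $M$. It is open and closed in $M$, and path connected. By Lemma~\ref{lem:descent}(ii) it meets $S$. We must show that $S\cap M'$ is connected. Suppose instead that $S\cap M'=S_{0}\sqcup S_{1}$ with nonempty closed sets $S_{0},S_{1}$. Both sets are then also open in $S$. Put
\begin{equation}\label{eq:minimax}
c=\inf_{\gamma}\ \max_{\gamma}\Phi,
\end{equation}
where $\gamma$ runs over the paths in $M'$ from $S_{0}$ to $S_{1}$. Such paths exist and $\Phi$ is bounded below on $M$, so $c$ is finite. We write $M'_{<c}$ and $M'_{\leq c}$ for the intersections of $M_{<c}$ and $M_{\leq c}$ with $M'$.

For $j=0,1$ let $U_{j}$ be the union of the path components of $M'_{<c}$ that meet $S_{j}$. These sets are open and possibly empty. They are disjoint by \eqref{eq:minimax}, and they cover $M'_{<c}$ by Lemma~\ref{lem:descent}(ii). Consider the compact sets
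\[
K_{j}=\overline{U_{j}}\cup(S_{j}\cap M'_{\leq c}),\qquad j=0,1,
\]
where the bar denotes closure. By Lemma~\ref{lem:descent}(i), $K_{0}\cup K_{1}=M'_{\leq c}$.

We claim that $K_{0}\cap K_{1}=\emptyset$. Let $z\in K_{0}\cap K_{1}$. If $z\in S$, say $z\in S_{0}$, then $z\in\overline{U_{1}}$. By Lemma~\ref{lem:valley} with $W=S_{0}$, a point of $U_{1}$ close to $z$ is joined to $S_{0}$ by a path of nonincreasing height. This path lies in $M'_{<c}$, so the point also belongs to $U_{0}$, which is impossible. If $z\notin S$, then $z\in\overline{U_{0}}\cap\overline{U_{1}}$. Since $U_{0},U_{1}$ are disjoint open sets covering $M'_{<c}$, we must have $\Phi(z)=c$. Now Lemma~\ref{lem:nopass} joins a point of $U_{0}$ to a point of $U_{1}$ within $M'_{<c}$, which is again impossible. This proves the claim.

Choose disjoint open subsets $O_{0}\supset K_{0}$ and $O_{1}\supset K_{1}$ of $M'$. The closed set
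\[
Z=\bigl(M'\setminus(O_{0}\cup O_{1})\bigr)\cup(S_{0}\setminus O_{0})\cup(S_{1}\setminus O_{1})
\]
does not meet $M'_{\leq c}$. As $M_{\leq c+1}$ is compact, there is $\varepsilon>0$ with $\Phi\geq c+\varepsilon$ on $Z$. A path from $S_{0}$ to $S_{1}$ avoiding $Z$ would start in $O_{0}$, end in $O_{1}$ and stay in $O_{0}\cup O_{1}$, which cannot happen. So every such path meets $Z$, and \eqref{eq:minimax} gives $c\geq c+\varepsilon$. This contradiction proves the theorem.\qed

\section{The classification}\label{sec:class}

\begin{proof}[Proof of Theorem~\ref{mthm:A}]
Let $u$ satisfy \eqref{eq:div}, and write $u=\kappa v^{k}$ with a form $v$ and $k$ as large as possible. Then $v$ is primitive, and it is null-preserving by Lemma~\ref{lem:null}(i),(ii). Its Milnor fiber is connected by Lemma~\ref{lem:milnor}(i). By Theorem~\ref{mthm:D} the real locus of this fiber is connected, so $\deg v\leq2$ by Lemma~\ref{lem:milnor}(ii). If $\deg v=1$, then $u$ is of the first type in \eqref{eq:models}. If $\deg v=2$, then $u$ is of the second type by Lemma~\ref{lem:null}(iii), where $d\geq2$ because $v$ is primitive.

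Conversely, write the forms \eqref{eq:models} as $u=\kappa r^{m}$. Here $r=x_{1}$ and $d=1$ in the first case, and $r=(x_{1}^{2}+\dots+x_{d}^{2})^{1/2}$ in the second. If $m=1$, then $\Delta_{\infty}u=0$. If $m\geq2$, then $r^{m-2}$ is a polynomial and
\begin{equation}\label{eq:radial}
\begin{aligned}
|\nabla u|^{2}&=\kappa^{2}m^{2}r^{2m-2},\\
\Delta_{\infty}u&=\kappa\,m(m-1)\,r^{m-2}\,|\nabla u|^{2},\\
\Delta u&=\kappa\,m(m+d-2)\,r^{m-2}.
\end{aligned}
\end{equation}
So \eqref{eq:div} holds.
\end{proof}

We can now find the homogeneous polynomial solutions of $\cL_{p}u=0$ for every real $p\neq2$.

\begin{corollary}\label{cor:allp}
Let $p\in\R\setminus\{2\}$. A form $u$ of degree $m\geq2$ satisfies $\cL_{p}u=0$ if and only if it is one of the forms \eqref{eq:models} and
\[
p=1-\frac{d-1}{m-1},
\]
where $d=1$ for the first type. In particular there is no such form for $p>1$, and for $p=1$ these forms are the multiples of powers of linear forms.
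\end{corollary}
\begin{proof}
Since $p\neq2$, the equation implies \eqref{eq:div}, so Theorem~\ref{mthm:A} applies. For the forms \eqref{eq:models}, formulas \eqref{eq:radial} give
\[
\cL_{p}u=\kappa^{3}m^{3}\bigl((d-1)+(p-1)(m-1)\bigr)\,r^{3m-4}.\qedhere
\]
\end{proof}

\section{The \texorpdfstring{$p$}{p}-Laplace and minimal surface equations}\label{sec:pde}

If a polynomial $w$ has degree $m\geq2$ and leading form $u$, then $\cL_{p}w$ has degree at most $3m-4$, and its homogeneous part of that degree is $\cL_{p}u$. This observation transfers Corollary~\ref{cor:allp} to inhomogeneous polynomials.

\begin{proof}[Proof of Theorem~\ref{mthm:B}]
(i) Let $w$ be a $p$-harmonic polynomial of degree $m\geq2$. On the nonempty open set $\{\nabla w\neq0\}$ it is a classical solution, so $\cL_{p}w\equiv0$. Its leading form then satisfies $\cL_{p}u=0$, contrary to Corollary~\ref{cor:allp}.

(ii) Given such an expansion, the $p$-harmonic functions $\varepsilon^{-m}\bigl(w(x_{0}+\varepsilon x)-w(x_{0})\bigr)$ converge to $u$ uniformly on compact subsets of $\R^{n}$ as $\varepsilon\downarrow0$. A locally uniform limit of $p$-harmonic functions is $p$-harmonic \cite[Chapter~6]{HKM93}. So $u$ is $p$-harmonic, contrary to (i).

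(iii) Let $x_{0}$ be a critical point of such a function $w$. The Taylor series of $w-w(x_{0})$ at $x_{0}$ is nonzero, since $w$ is analytic and nonconstant on a connected set. Its first nonzero homogeneous term has degree at least $2$, contrary to (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:C}]
(i) We may assume $m\geq2$. By Euler's identity the level set $\{u=c\}$ is smooth and transversal to the rays from the origin. The homogeneous polynomial $\cL_{1}u$ vanishes on a nonempty open part of it, hence on an open cone, hence identically. Now apply Corollary~\ref{cor:allp}.

(ii) Let $w$ be a polynomial solution of degree $m\geq2$, with $w(0)=0$ and leading form $u$. Equation \eqref{eq:mse} reads $\Delta w+\cL_{1}w=0$. Since $3m-4>m-2$, we get $\cL_{1}u=0$. By Corollary~\ref{cor:allp} we may assume that $u=\kappa x_{1}^{m}$.

This leading form is excluded by the structure theorem of \cite{Guo24}. For completeness we give the standard blow-down argument. It uses three facts, for which we refer to \cite{Simon83} and \cite[Section~2]{Guo24}.
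\begin{itemize}
\item[(a)] The subgraph of an entire solution of \eqref{eq:mse} minimizes perimeter in every ball of $\R^{n+1}$.
\item[(b)] If sets with this minimizing property converge in $L^{1}_{\mathrm{loc}}$, then their perimeter measures converge, as Radon measures, to that of the limit \cite[Theorem~37.2]{Simon83}.
\item[(c)] Let $\Sigma\subset\R^{n+1}$ be a smooth properly embedded minimal hypersurface through $0$, and let $\omega_{n}$ be the volume of the unit $n$-ball. Then $\Theta(R)=\mathcal{H}^{n}(\Sigma\cap B_{R})/(\omega_{n}R^{n})$ is nondecreasing, tends to $1$ as $R\to0$, and is constant only if $\Sigma$ is a cone \cite[\S17]{Simon83}.
\end{itemize}

Let $\Sigma$ be the graph of $w$ and $F=\{(x,t):t<w(x)\}$. If $x_{1}\neq0$, then $R^{-1}w(Rx)$ tends to $+\infty$ or $-\infty$ as $R\to\infty$, according to the sign of $\kappa x_{1}^{m}$. Hence $R^{-1}F$ converges in $L^{1}_{\mathrm{loc}}$ to $\{\kappa x_{1}^{m}>0\}\times\R$. Up to a null set, this limit is a half-space if $m$ is odd, and it is empty or all of $\R^{n+1}$ if $m$ is even. By (a) and (b), $\Theta(R)$ tends to $1$ or to $0$ as $R\to\infty$. By (c), $\Theta\equiv1$ and $\Sigma$ is a cone. So $w$ is homogeneous of degree $1$, which contradicts $m\geq2$.
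\end{proof}

\begin{remark}
Theorem~\ref{mthm:A} also describes the critical points of solutions of equations with a right side. Let $w$ and $\Lambda$ be $C^{\infty}$ near $0$ with $\Delta_{\infty}w=\Lambda|\nabla w|^{2}$. This covers the smooth solutions of $\cL_{p}w=f\,|\nabla w|^{2}$ with smooth $f$ and $p\neq2$. Suppose that the Taylor series of $w-w(0)$ at $0$ begins with a form $u$ of degree $m\geq2$. The series of $|\nabla w|^{2}$ has order $2m-2$, and that of $\Delta_{\infty}w$ has order at least $3m-4$. So $\Lambda$ has order at least $m-2$, and the terms of degree $3m-4$ show that $u$ satisfies \eqref{eq:div}. Hence $u$ is one of the forms \eqref{eq:models}.
\end{remark}

\section{Concluding remarks}\label{sec:final}

\medskip\noindent\textbf{Summary.}
For a primitive form of degree at least $3$, the Milnor fiber is connected and its real locus is not. The Lie norm therefore has a mountain pass off the real locus. At this point $\nabla u$ is null, and the trajectory of \eqref{eq:flow} through it is not a null curve. The Laplace equation allows such points, as in Example~\ref{ex:fermat}, but the equation $\cL_{p}u=0$ with $p\neq2$ does not. The whole argument takes place in compact subsets of $M$, so the complex singularities of $\{u=0\}$ never have to be analyzed.

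\medskip\noindent\textbf{Questions.}
\begin{itemize}
\item[(1)] Which inhomogeneous polynomials satisfy \eqref{eq:div}? Polynomials in a linear function, or in the squared distance from an affine subspace, do. Theorem~\ref{mthm:A} determines only the leading form of a solution.
\item[(2)] Can a nonaffine entire solution of \eqref{eq:mse} be a rational or an algebraic function? The complexified level sets may then be singular or approach the origin, and the argument of Section~\ref{sec:locus} does not apply as it stands.
\item[(3)] By Theorem~\ref{mthm:B}(ii), a $p$-harmonic function that is $C^{\infty}$ near a critical point is constant to infinite order there. Must it be constant near that point? This is a case of the strong unique continuation problem for the $p$-Laplace equation, which we do not address.
\end{itemize}

\end{document}
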